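\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\def\T{\mathbb T}
\def\ep{\epsilon}
\def\la{\lambda}
\def\om{\omega}
\def\JJ{\mathcal J}
\def\LL{\mathcal L}
\def\bp{\bar p}
\def\bu{\bar u}
\def\ls{\lesssim}
\def\<{\langle}
\def\>{\rangle}
\def\wick{{:}\phi^2{:}}
\def\qed{{\hfill $\square$ \bigskip}}

\begin{document}

\title{Intersection local times and isomorphism theorems\\ for the $\Phi^4_3$ field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct self-repelling Brownian paths in a distribution valued environment in three dimensions. We use them to prove the isomorphism theorems of Dynkin, Sznitman and Le Jan for the $\Phi^4_3$ field on the torus, for every coupling constant and mass. This gives a rigorous form to Symanzik's representation of the field by interacting paths and loops.
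\end{abstract}

\section{Introduction}

Symanzik \cite{Sym} proposed to represent the Euclidean $\phi^4$ field by a gas of Brownian paths which repel each other where they intersect. We consider this representation in three dimensions. It calls for measures of the form
\begin{equation}
\exp\Big(-\la\int \wick(x)L(dx)-\la\int L(x)^2\,dx\Big)\,\mu(d\phi)\prod_i P(d\om_i),\label{formal}
\end{equation}
where $\mu$ is the law of the field, $P$ is a Brownian path measure and $L$ is the total occupation measure of the paths $\om_i$. Since $L$ has no density and $\phi$ is only a distribution, (\ref{formal}) has to be renormalized.

In the plane one can renormalize the exponent itself. This goes back to Varadhan's appendix to \cite{Sym}. Dynkin \cite{D} developed it into isomorphism theorems relating renormalized intersection local times to Wick powers of the free field; for loop soups see \cite{LJ,LMR}. Rosen \cite{R} proved such a theorem for random interlacements, extending that of Sznitman \cite{Sz}. His identity for two-fold intersections contains the two terms in the exponent of (\ref{formal}), together with the fourth Wick power. Its hypothesis can only hold in dimensions one and two.

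In dimension three the interacting measures have no densities. The $\Phi^4_3$ measure is singular with respect to the free field \cite{BG}. The Edwards measure for one self-repelling path, constructed by Westwater \cite{W} and Bolthausen \cite{Bo}, is singular with respect to Wiener measure. On a lattice, Symanzik's representation was established by Brydges, Fr\"ohlich and Spencer \cite{BFSp}, see also \cite{FKSS}, and it was used in \cite{BFS1,BFS2} to bound correlation functions uniformly in the mesh. As far as we know, the relation between the continuum field and continuum paths has remained formal; see the discussion in \cite[Section 1.2]{AKLN}. We construct (\ref{formal}), show that it is the scaling limit of the lattice representation, and prove isomorphism theorems for it.

Let $\T=\mathbb R^3/\mathbb Z^3$. Fix $\la>0$ and $m\in\mathbb R$ and set $g=2\la$. Let $p_t$ be the heat kernel of $\Delta$ and $u=\int_0^\infty e^{-t}p_t\,dt$. Let $P_t^{x,y}$ be the Brownian bridge measure, with mass $p_t(x,y)$. A path $\om$ has lifetime $\zeta(\om)$ and occupation measure $L_\om$. For a distribution $V$ put $\|V\|_{-a}=\sup_{0<r\le1}r^{a/2}\|p_rV\|_\infty$. We call $(V,c)$ {\em admissible} if $c$ is a continuous function with $0\le c(r)\le C_0(1+1/r)$ for $r>0$, and
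\begin{equation}
B:=1+\|V\|_{-9/8}+\int_0^1\|Z_r\|_{-1/2}\,dr<\infty,\qquad Z_r:=(p_{r/2}V)^2-c(r).\label{B}
\end{equation}
When $V$ and $c$ are bounded and $v$ is a bounded even probability density, define
\begin{equation}
Q_t^{x,y}(d\om)=\exp\Big(-\<V,L_\om\>-\frac g2\<L_\om,v*L_\om\>+(ga_1-b)t\Big)P_t^{x,y}(d\om),\label{Q}
\end{equation}
where
\begin{gather*}
a_1=\int vu,\qquad a_2=\int u\,(v*u)^2+\int v\,\big(u*u*(vu)-a_1\,u*u\big),\\
b=m+g^2a_2+\int_0^\infty e^{-r}c(r)\,dr.
\end{gather*}
Here $\<L_\om,v*L_\om\>-2a_1t$ is the usual approximate renormalized self-intersection local time. The further subtraction $b$ is needed in dimension three.

Let $\chi$ be a smooth even probability density supported in the unit ball and $\chi_\delta=\delta^{-3}\chi(\cdot/\delta)$. The intersection local time of two paths is
\begin{equation}
J(\om,\om')=\liminf_{j\to\infty}J^{2^{-j}}(\om,\om'),\qquad J^\delta(\om,\om')=\<L_\om,\chi_\delta*L_{\om'}\>.\label{J}
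\end{equation}

\begin{theorem}\label{th-Q}
Let $(V,c)$ be admissible. In (\ref{Q}) use $p_\delta V$, $c(\cdot+2\delta)$ and $\chi_\delta$ for $V$, $c$ and $v$. As $\delta\to0$ these measures converge weakly, for all $t,x,y$, to a finite measure $Q_t^{V;x,y}$ on continuous paths which does not depend on $\chi$. Under a product of two such measures, (\ref{J}) is a limit, almost everywhere and in all $L^p$.
\end{theorem}

We now describe the field. For $\ep=2^{-j}$ let $\T_\ep=\ep\mathbb Z^3/\mathbb Z^3$, write $\int dx$ for $\ep^3\sum_x$, and let $u$ also denote the kernel of $(1-\Delta)^{-1}$ on $\T_\ep$. Set
\begin{equation}
\mu_\ep(d\phi)\propto\exp\Big(-\int\Big[\frac12|\nabla\phi|^2+\frac\la4\phi^4+\frac{m_\ep}2\phi^2\Big]dx\Big)d\phi,\label{mu}
\end{equation}
where $m_\ep=m-3\la u(0)+6\la^2\int u^3$. These measures are known to converge to the $\Phi^4_3$ measure $\mu$; we write $E$ for its expectation. We show that for smooth $f$ the limit
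\begin{equation}
\wick(f)=\lim_{r\to0}\int\big((p_r\phi)^2(x)-p_{2r}u(0)\big)f(x)\,dx\label{wick}
\end{equation}
exists weakly in $L^2(\mu)$ and defines a random distribution. Put
\begin{equation}
\xi=\tfrac12\wick,\qquad V=g\xi,\qquad c(r)=2\la^2\int p_r(x)u(x)^2\,dx.\label{Vc}
\end{equation}
For ${\bf x},{\bf y}\in\T^n$, the precise form of (\ref{formal}) is
\begin{equation}
M_{\bf x,y}(d\phi,d\om_1,\dots,d\om_n)=\mu(d\phi)\,e^{-g\sum_{i<j}J(\om_i,\om_j)}\prod_{i=1}^n\int_0^\infty Q_t^{V;x_i,y_i}(d\om_i)\,dt.\label{M}
\end{equation}
We write $L=\sum_iL_{\om_i}$. A {\em cylinder function} is a function $\Psi=\psi(\phi(f_1),\dots,\phi(f_k))$, with the $f_i$ smooth and $\psi$ bounded together with all its derivatives. We set $\partial_y\Psi=\sum_i(\partial_i\psi) f_i(y)$. The following is our main result.

\begin{theorem}[Isomorphism Theorem]\label{th-iso}
For every $\la>0$ and $m\in\mathbb R$ the limit (\ref{wick}) exists and (\ref{Vc}) is almost surely admissible. If $x_i\ne y_i$ for all $i$, then $M_{\bf x,y}$ is finite and is the weak limit of the corresponding lattice measures. For all bounded measurable $F$ the following hold.

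(i) For smooth $f_1,\dots,f_{2n}$,
\begin{equation}
E\Big(\prod_{i=1}^{2n}\phi(f_i)\,F(\xi)\Big)=\sum_\pi\int M_\pi\big(F(\xi+L)\big)\prod_{i=1}^{2n}f_i(z_i)\,dz_i,\label{dynkin}
\end{equation}
where $\pi$ runs over the pairings of $z_1,\dots,z_{2n}$ and $M_\pi$ is (\ref{M}) with the pairs of $\pi$ as endpoints.

(ii) For $\alpha>0$ let $\mathcal Z=Ee^{\sqrt2\alpha\phi(1)}$. Then
\[
\mathcal P_{\alpha^2}=\frac1{\mathcal Z}\sum_{n=0}^\infty\frac{\alpha^{2n}}{n!}\int_{\T^n\times\T^n}M_{\bf x,y}\,d{\bf x}\,d{\bf y}
\]
is a probability measure, and
\begin{equation}
\Big\{\tfrac12\wick+L,\ \mathcal P_{\alpha^2}\Big\}\stackrel{law}{=}\Big\{\tfrac12\wick,\ \mathcal Z^{-1}e^{\sqrt2\alpha\phi(1)}\mu\Big\}.\label{sznit}
\end{equation}

(iii) For smooth $f$ and any cylinder function $\Psi$,
\begin{equation}
E\big(\phi(f)\Psi(\phi)F(\xi)\big)=\iint f(x)\,M_{x,y}\big(\partial_y\Psi(\phi)F(\xi+L)\big)\,dx\,dy.\label{ibp}
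\end{equation}
\end{theorem}

With $F=1$, (\ref{dynkin}) is Symanzik's formula for the Schwinger functions, and (\ref{ibp}) is an integration by parts formula for $\Phi^4_3$ which has a nonnegative kernel and contains no renormalized cube. To understand (\ref{sznit}), take $\la=0$ and $m=1$. The paths are then independent of the field and form the interlacement at level $\alpha^2$ of Brownian motion killed at rate one. The right hand side has the law of $\frac12\wick+\sqrt2\alpha\phi+\alpha^2$, and we recover Sznitman's theorem in the form given in \cite{R}. For $\la>0$, (\ref{sznit}) is the three dimensional counterpart of the identity obtained by exponentiating the two-fold case of Rosen's theorem.

The Wick square can itself be resolved into loops.

\begin{theorem}\label{th-loop}
There is a random countable collection $\LL$ of continuous loops, defined jointly with a distribution $\xi$ having the law of $\frac12\wick$ under $\mu$, with the following properties. For smooth $f$,
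\begin{equation}
\xi(f)-E\xi(f)=\lim_{\tau\to0}(Y_\tau-EY_\tau)\ \mbox{ in }L^1,\qquad Y_\tau=\sum_{\om\in\LL,\ \zeta(\om)>\tau}L_\om(f).\label{occ}
\end{equation}
For all measurable $F\ge0$,
\begin{equation}
E\sum_{\om\in\LL}F(\om,\LL\setminus\{\om\})=\frac12E\int_\T dx\int_0^\infty\frac{dt}t\int F(\om,\LL)\,Q_t^{g\xi;x,x}(d\om).\label{gibbs}
\end{equation}
The pair $(\LL,\xi)$ is the limit in law of Symanzik's loop gas on $\T_\ep$ and its renormalized occupation field.
\end{theorem}

Our results concern the one-component field in finite volume. We take as known the convergence of $\mu_\ep$, a bound on its two-point function and some classical correlation inequalities. These are stated in Section \ref{sec-prelim}.

Several ideas in the proof of Theorem \ref{th-Q} have earlier sources. The dyadic splitting of a path is that of Varadhan and Westwater. Positivity of the interaction between the pieces is used in \cite{BFF,Bo}, where $V=0$; an unpublished study of the lattice approximation for $V=0$, by Albeverio, Bolthausen and Zhou, is cited in \cite{AKLN}. Conditions such as (\ref{B}), on a distribution together with a renormalized square, come from singular stochastic PDE \cite{H}. Path measures in such environments, without self-repulsion, are constructed in \cite{CC}. The summation in Lemma \ref{lem-apriori} is that of the sewing lemma \cite{G}, and uniqueness is proved by Lindeberg's replacement method.

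Section \ref{sec-lat} gives the isomorphism on the lattice, where it is well known. Section \ref{sec-Q} proves Theorem \ref{th-Q} and Section \ref{sec-iso} proves Theorem \ref{th-iso}, subject to Lemmas \ref{lem-pert} and \ref{lem-field}. These are proved in Section \ref{sec-lem}. Theorem \ref{th-loop} is proved in Section \ref{sec-loop}.

\section{Preliminaries on heat kernels and the $\phi^4$ field}\label{sec-prelim}

We treat $\T$ and $\T_\ep$ together, setting $\ep=0$ for $\T$. On $\T_\ep$, $p_t$ and $P_t^{x,y}$ refer to the continuous time random walk generated by the lattice Laplacian, $\nabla$ is a difference quotient, and measures are identified with their densities. Let
\[
\rho_t=\sqrt t+\ep,\qquad w_t(x)=(1+|x|/\rho_t)^8,\qquad \bp_t=\rho_t^{-3}/w_t,\qquad \bu(x)=(|x|+\ep)^{-1}.
\]
We write $\bp_t(x,y)=\bp_t(x-y)$, and likewise for other kernels. On $\T_\ep$ we replace $r$ by $\rho_r^2$ in the factor $r^{a/2}$ defining $\|\cdot\|_{-a}$ and in the bound required of $c$. Constants in $\ls$ never depend on $\ep$ or $v$. They may depend on $\la,m,C_0$, on the number of paths, on the order of a moment, and on a fixed upper bound for the times.

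We use the standard estimates
\begin{equation}
|\nabla^kp_t(x)|\ls\rho_t^{-3-k}e^{-|x|/\rho_t},\qquad p_t(x)\gtrsim\rho_t^{-3}\ \mbox{ if }|x|^2\le t,\qquad u\ls\bu,\label{heat}
\end{equation}
and the uniform convergence, for fixed $t>0$, of the lattice kernels $\nabla^kp_t$. Also
\begin{equation}
\bp_t(x+z)\le w_t(z)\bp_t(x),\qquad \bp_s\le(t/s)^{3/2}\bp_t\ \mbox{ for }s\le t,\label{shift}
\end{equation}
and, if $t=\sum s_i$ and $z=\sum z_i$,
\begin{equation}
\min_i\bp_{s_i}(z_i)\ls\bp_t(z).\label{3p}
\end{equation}
For (\ref{3p}) choose the largest $s_i$ if $|z|\le\rho_t$, and the largest $|z_i|$ otherwise. In particular $\bp_s*\bp_t\ls\bp_{s+t}$. Products such as $p_sVp_{s'}$ are operator products, with $V$ acting by multiplication.

\begin{lemma}\label{lem-norm}
Let $0<a<2$.

(i) For $0<r\le1$, $|\<V,F\>|\ls\|V\|_{-a}\,\rho_r^{-a}(\|F\|_1+\rho_r^2\|\Delta F\|_1)$. Consequently
\begin{equation}
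|p_sVp_{s'}|\ls\|V\|_{-a}(s\wedge s')^{-a/2}\,\bp_{s+s'},\label{pVp}
\end{equation}
and each derivative in the first variable costs a further factor $\rho_s^{-1}$.

(ii) Let $V$ be random, under any finite measure. If $\|p_rV(x)\|_{L^q}\le\Lambda\rho_r^{-a'}$ for all $x$ and $r\le 1$, and $a'+3/q<a$, then the $L^q$ norm of $\|V\|_{-a}$ is $\ls\Lambda$.
\end{lemma}

{\bf Proof: } For (i) write $V=p_rV-\int_0^r\Delta p_sV\,ds$. To get (\ref{pVp}) take $F=p_s(x,\cdot)p_{s'}(\cdot,y)$ and $r=s\wedge s'$. For (ii), $\|p_rV\|_\infty$ decreases in $r$ and is $\ls\rho_r^{-3/q}\|p_{r/2}V\|_{L^q(dx)}$. Sum over dyadic $r\ge\ep^2$, adding the term $r=0$ on the lattice.\qed

Let $\<\cdot\>$ denote expectation under $\mu_\ep$. For a real function $\ell$ let $\<\cdot\>_\ell$ denote expectation under the probability measure proportional to $e^{-\la\int\ell\phi^2}\mu_\ep$. Put $S_\ell(x,y)=\<\phi_x\phi_y\>_\ell$ and $S=S_0$. We use three known facts.

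\medskip
(F1) As $\ep=2^{-j}\to0$, $\mu_\ep$ converges weakly to $\mu$, as a law on distributions, and $\sup_\ep\|S\|_1<\infty$. See \cite{P}, \cite{GH}, \cite[Theorem 2.2]{HS} and \cite[Section 1]{BD}. Tori of other sizes correspond to other values of $\la$ and $m$ by scaling.

(F2) For each $\la$ and all sufficiently large $m$, $\sup_\ep\|S-u\|_\infty<\infty$. This is the main estimate of \cite{BFS2}; for the torus see \cite[Section 4]{BD}.

(F3) $S_\ell$ is nonnegative and decreasing in $\ell$ (Griffiths). The fourth cumulant $u_4$ of $\<\cdot\>_\ell$ satisfies the Lebowitz and first skeleton inequalities \cite{BFS1},
\begin{equation}
-6\la\int\prod_{i=1}^4S_\ell(x_i,z)\,dz\le u_4(x_1,\dots,x_4)\le0.\label{u4}
\end{equation}
Increasing functions of $(\phi_x^2)$ are nonnegatively correlated under $\<\cdot\>_\ell$.

\medskip
The last statement is the FKG inequality. It applies because, up to single site factors, the density of $|\phi|$ is an Ising partition function with couplings proportional to $|\phi_x||\phi_y|$, and its logarithm has nonnegative mixed derivatives by Griffiths' inequalities.

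These facts give, for every $m$,
\begin{equation}
\|S-u\|_\infty\ls1,\qquad S\ls\bu.\label{S}
\end{equation}
Indeed, (F3) gives $0\le-\partial_mS\le S*S$. Since $\|S*S\|_2\le\|S\|_1\|S\|_2$, Gronwall's inequality, started from a large mass, bounds $\|S\|_2$. Then $\|\partial_mS\|_\infty\le\|S\|_2^2$ is bounded.

Fields are regarded as elements of $H^{-2}(\T)$. Paths converge if their lifetimes converge and, after a linear time change, they converge in the Skorokhod topology.

\section{The lattice model}\label{sec-lat}

On $\T_\ep$ put $\xi=\frac12(\phi^2-u(0))$, define $V$ and $c$ by (\ref{Vc}), and take $v=\delta_0$ in (\ref{Q}). Then $a_1=u(0)$, $a_2=\int u^3$ and $b=m+(4+2)\la^2\int u^3$. With $U(\ell)=\int(\la\ell^2+(m_\ep-1)\ell)$ we therefore have
\begin{equation}
Q_t^{x,y}(d\om)=e^{U(\phi^2/2)-U(\phi^2/2+L_\om)}\,e^{-t}P_t^{x,y}(d\om).\label{QU}
\end{equation}
Thus the subtractions needed for the path match those needed for the field. Define $M^\ep_{\bf x,y}$ as in (\ref{M}), using $\mu_\ep$, (\ref{QU}) and $J(\om,\om')=\<L_\om,L_{\om'}\>$. The next lemma is due to \cite{BFSp,D}.

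\begin{lemma}\label{lem-bfs}
Let $F$ be bounded, let $\Psi$ be smooth with polynomially bounded derivatives, and let $\partial_y=\ep^{-3}\partial/\partial\phi_y$. Then
\[
\<\phi_x\Psi(\phi)F(\xi)\>=\int M^\ep_{x,y}\big(\partial_y\Psi(\phi)F(\xi+L)\big)\,dy.
\]
\end{lemma}

{\bf Proof: } Let $E_0$ refer to the Gaussian field with covariance $u$. For $F(\ell)=e^{-\<k,\ell\>}$ with $k\ge0$, Gaussian integration by parts and the Feynman--Kac formula for $(1-\Delta+k)^{-1}$ give
\[
E_0\big(\phi_x\Psi F(\phi^2/2)\big)=\int dy\int_0^\infty e^{-t}\,E_0P_t^{x,y}\big(\partial_y\Psi\,F(\phi^2/2+L)\big)\,dt.
\]
By uniqueness of Laplace transforms this holds for all bounded measurable $F$. Replace $F$ by $Fe^{-U}$ and use (\ref{QU}).\qed

The lemma can be iterated, by including in $F$ the factors $e^{-g\<\xi,L_{\om_i}\>}$ of the paths already present. Their shifts produce the factors $e^{-gJ}$. This gives the lattice form of (\ref{dynkin}).

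We record three properties of $M^\ep_{\bf x,y}$. First, given the paths, $\phi$ has the law $\<\cdot\>_L$. Second, apply the lemma with $\Psi=\phi_{y_n}$ and $F=e^{-g\<\xi,\ell\>}$, where $\ell$ is the total occupation density of the first $n-1$ paths. This shows that integrating out the last path gives the factor $S_\ell(x_n,y_n)\le S(x_n,y_n)$. Hence
\begin{equation}
M^\ep_{\bf x,y}(1)\le\prod_iS(x_i,y_i).\label{gauss}
\end{equation}
Third, $L_{\om_i}(z)M^\ep_{\bf x,y}$ is the image under concatenation of the measure in which the pair $(x_i,y_i)$ is replaced by the two pairs $(x_i,z),(z,y_i)$. We refer to this as {\em cutting} at $z$.

Since $\bu(x,z)\bu(z,y)\ls\bu(x,y)(\bu(x,z)+\bu(z,y))$ and $p_r\bu\ls\rho_r^{-1}$, cutting $q$ times and using (\ref{gauss}) gives $M^\ep_{\bf x,y}(p_rL(z)^q)\ls\rho_r^{-q}\prod\bu(x_i,y_i)$. By Lemma \ref{lem-norm}(ii), for all $q$,
\begin{equation}
M^\ep_{\bf x,y}\big(\|L\|_{-9/8}^q\big)\ls\prod_i\bu(x_i,y_i).\label{Lmom}
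\end{equation}

\section{Renormalized path measures}\label{sec-Q}

In this section $V$ is deterministic. A {\em model} is a family (\ref{Q}) with $V$ and $c$ bounded, either on $\T_\ep$ with $v=\delta_0$ or on $\T$ with $v$ smooth. A sequence of models {\em converges to} $(V,c)$ if $\ep\to0$ or $\ep=0$, the supports of $v$ shrink to $0$, $V_n\to V$ as distributions, $c_n\to c$ pointwise, the constants $C_0$ and $B$ stay bounded, and
\begin{equation}
\lim_{\tau\to0}\limsup_n\int_0^\tau\|Z_{n,r}\|_{-1/2}\,dr=0.\label{ui}
\end{equation}
By Fatou's lemma $(V,c)$ then satisfies (\ref{B}). For several paths put $\JJ=\sum_{i<j}J_{ij}$, where $J_{ij}=\<L_{\om_i},v*L_{\om_j}\>$ in a model and $J_{ij}=J(\om_i,\om_j)$ in the limit.

\begin{theorem}\label{th-conv}
Suppose that a sequence of models converges to $(V,c)$ and that the endpoints converge. Then $Q_t^{x,y}$ converges weakly to a finite measure $Q_t^{V;x,y}$ on continuous paths, which does not depend on the sequence. The measures $e^{-g\JJ}\bigotimes_iQ_{t_i}^{x_i,y_i}$ converge weakly to $e^{-g\JJ}\bigotimes_iQ_{t_i}^{V;x_i,y_i}$, and the last assertion of Theorem \ref{th-Q} holds.
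\end{theorem}

This contains Theorem \ref{th-Q}, since for the models in that theorem $Z_r$ is simply replaced by $Z_{r+2\delta}$.

Let $K_t(x,y)$ be the mass of $Q_t^{x,y}$ and let $\gamma=\frac12\<L,v*L\>-a_1t$. For $0\le\eta\le1$ consider the weight
\begin{equation}
\exp\big(-\eta(\<V,L\>+g\gamma)-\eta^2bt\big),\label{eta}
\end{equation}
which is the weight in (\ref{Q}) when $\eta=1$. The Taylor expansion of the corresponding mass begins $p_t+\eta K^{(1)}_t+\eta^2K_t^{(2)}$, where
\[
K_t^{(1)}=-A_t-g\Gamma_t,\qquad A_t=\int_0^tp_sVp_{t-s}\,ds,\qquad \Gamma_t(x,y)=P_t^{x,y}(\gamma).
\]
Set $\theta=3/8$. The following lemma is proved in Section \ref{sec-lem}.

\begin{lemma}\label{lem-pert}
For $t\le1$ and $j=1,2$, $|K_t^{(j)}|\ls B^2t^{j\theta}\bp_t$. We have $|\Gamma_t|\ls t^{1/2}\bp_t$ for $t\le1$ and $|\Gamma_t|\ls t^2$ for all $t\ge1$, and on the lattice $\int_0^\infty e^{-t}\Gamma_t\,dt=0$. Along a convergent sequence of models each of these kernels converges uniformly in $x,y$, to a limit depending only on $(V,c)$.
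\end{lemma}

Since $3\theta>1$, these two orders turn out to determine the whole measure. Let $t=s_0+\dots+s_k$, $z_0=x$ and $z_{k+1}=y$. Splitting the path into $k+1$ pieces gives
\begin{equation}
Q_t^{x,y}=\int e^{-g\JJ}\bigotimes_{i=0}^kQ_{s_i}^{z_i,z_{i+1}}\,dz_1\cdots dz_k.\label{split}
\end{equation}
Let $q_{\bf s}(z)$ be the mass of the integrand and $\bar q_{\bf s}(z)=\prod_i\bp_{s_i}(z_i,z_{i+1})$. The measure $Q_t^{x,y}(L^{\otimes k})$ has a density $N_t^k$, which is the sum of $\int q_{\bf s}\,d{\bf s}$ over the orderings of $z_1,\dots,z_k$. We put $N_t^0=K_t$. By (\ref{3p}) and $\|\bp_s\|_2\ls s^{-3/4}$,
\begin{equation}
\|\bar q_{\bf s}\|_2\ls\bp_t(x,y)\sum_j\prod_{i\ne j}s_i^{-3/4},\qquad\int\|\bar q_{\bf s}\|_2\,d{\bf s}\ls t^{k/4}\bp_t(x,y).\label{L2}
\end{equation}

Let $G_n=(\bigotimes_iQ_{s_i}^{z_i,z_{i+1}})(\JJ^n)$. Expanding the power, $G_n$ is a finite sum of multilinear forms in the densities $N^{k_i}_{s_i}$ of the pieces, with $k_i\le n$ and $\sum k_i=2n$. After convolutions with $v$, which are contractions of $L^2$, each variable of integration occurs in exactly two different factors. By repeated use of the Cauchy--Schwarz inequality,
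\begin{equation}
\mbox{each of these forms has norm at most 1 on }\textstyle\prod_iL^2.\label{multi}
\end{equation}

Let $\Pi$ denote a polynomial which may change from line to line. Suppose that $K_s\le\kappa\bp_s$ for $s\le\max s_i$. Since $\JJ\ge0$, (\ref{L2}) gives $\|N_s^k\|_2\le\Pi(\kappa)s^{k/4}\bp_s$ for these $s$. Hence
\begin{equation}
\Big(\bigotimes_lQ_{s_l}^{z_l,z_{l+1}}\Big)(J_{ij}^n)\le\Pi(\kappa)(s_is_j)^{n/4}\bar q_{\bf s},\label{Jmom}
\end{equation}
and by Taylor's formula
\begin{equation}
\Big|q_{\bf s}-\sum_{j<n}\frac{(-g)^j}{j!}G_j\Big|\le\Pi(\kappa)\,g^nt^{n/2}\,\bar q_{\bf s}.\label{taylor}
\end{equation}
All of this holds for the weight (\ref{eta}), with $\eta g$ in place of $g$.

\begin{lemma}\label{lem-apriori}
There is a constant $C$ such that in every model, for $t\le t_0:=C^{-1}B^{-C}$,
\begin{equation}
|K_t-p_t-K_t^{(1)}-K_t^{(2)}|\le CB^Ct^{9/8}\bp_t.\label{apriori}
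\end{equation}
On bounded time intervals $K_t\le C(B)\bp_t$.
\end{lemma}

{\bf Proof: } We use the weight (\ref{eta}). For a smooth function $F(\eta)$ with values in a normed space, let $R_jF$ be $F$ minus its Taylor polynomial of degree $j-1$ at $0$, with $R_0F=F$. Say that $F=O_n(\kappa)$ {\em at time $t\le1$} if
\[
\|R_jF(\eta)\|\le\kappa(\eta t^\theta)^j\qquad\mbox{for }0\le j\le n,\ 0\le\eta\le1.
\]
This property persists when $t$ is increased, and is preserved by bounded multilinear maps, the constants being multiplied. If $F=O_{n-1}(\kappa)$ then $\eta t^\theta F=O_n(\kappa)$. A smooth function bounded by $\kappa(\eta t^\theta)^n$ is $O_n(\kappa)$.

Suppose that for some $t_1\le1/2$
\begin{equation}
K_s=O_2(\kappa\bp_s)\ \mbox{ at time $s$, for all }s\le t_1.\label{hyp}
\end{equation}
We claim that $N_s^k=O_n(\Pi(\kappa)s^{k/4}\bp_s)$ in $L^2$ at time $s\le t_1$, for $k,n\le2$. The case $n=0$ was noted above. Given the case $n-1$, use (\ref{taylor}) for a path of lifetime $s$. The term $G_0=\prod K_{s_i}$ is covered by (\ref{hyp}). For $j\ge1$, (\ref{multi}) gives $G_j=O_{n-1}(\Pi(\kappa)s^{j/2}\bar q_{\bf s})$, so that $\eta^jG_j=O_n(\Pi(\kappa)\bar q_{\bf s})$, since $\theta<1/2$. The same holds for the remainder. The claim follows from (\ref{L2}).

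Now apply (\ref{taylor}) with $n=3$ to two pieces of length $s\le t_1$. In the same way $K_{2s}-K_sK_s=O_3(\Pi(\kappa)\bp_{2s})$ at time $2s$. Since $K_s-p_s$ vanishes at $\eta=0$, (\ref{hyp}) shows that $(K_s-p_s)^2$ obeys the same bound. Therefore $D_s=R_3K_s$ satisfies
\[
D_{2s}=D_sp_s+p_sD_s+\mathcal E_{2s},\qquad|\mathcal E_{2s}|\le\Pi(\kappa)(\eta s^\theta)^3\bp_{2s}.
\]
Iterate this, starting from $t\le2t_1$. At stage $l$ there are $2^l$ error terms $p_a\mathcal E_\tau p_{t-a-\tau}$ with $\tau=2^{-l}t$. In a fixed model the exponent in (\ref{eta}) is a quadratic polynomial in $\eta$ with coefficients $O(t)$. Hence $D_\tau=O(\tau^2)p_\tau$, and the sum of the $2^l$ terms containing $D_\tau$ tends to $0$. As $3\theta>1$,
\begin{equation}
|D_t|\le\Pi(\kappa)\eta^3\sum_l2^l(2^{-l}t)^{3\theta}\,\bp_t\le\Pi(\kappa)(\eta t^\theta)^3\bp_t,\qquad t\le2t_1.\label{D}
\end{equation}

By Lemma \ref{lem-pert} the Taylor coefficients of order $j\le2$ are at most $B_0t^{j\theta}\bp_t$, where $B_0$ is a constant times $B^2$. Take $\kappa=4B_0$ and choose $t_0\le1/2$ so that $\Pi(\kappa)t_0^\theta\le B_0$ for the last polynomial in (\ref{D}). Then (\ref{D}) gives (\ref{hyp}) up to time $(2t_1)\wedge t_0$. In a fixed model $K_t\le(1+O(t))p_t$ and $|R_jK_t|\le O(t)\eta^jp_t$ for $j=1,2$. Since $2\theta<1$, (\ref{hyp}) holds for some $t_1>0$. Hence it holds for $t_1=t_0$, and (\ref{D}) with $\eta=1$ is (\ref{apriori}). The last assertion follows from $K_{s+t}\le K_sK_t$.\qed

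{\bf Proof of Theorem \ref{th-conv}: } In this proof constants may depend on $\sup B$.

{\em Regularity.} Suppose that some pieces in (\ref{split}) have length at most $2\tau$. Delete from $\JJ$ all terms involving them, and then replace their masses $K$ by $p$. By (\ref{Jmom}) and Lemmas \ref{lem-pert} and \ref{lem-apriori}, this changes the integral of any bounded function of the other pieces by $\ls\tau^{1/4}\bar q_{\bf s}$. We use this twice.

First take the initial and final pieces to be short. If $F$ is a bounded function of the positions at fixed times in $(0,t)$, the modified expression for $Q_t^{x,y}(F)$ depends on $(t,x,y)$ only through two heat kernels. Hence the functions $(t,x,y)\mapsto Q_t^{x,y}(F)$ are locally equicontinuous along the sequence.

Next consider $q_{\bf s}(z_1,z_2)$ with all $s_i\ge4\tau$, and insert a piece of length $\tau$ on each side of $z_1$ and of $z_2$. The modified expression depends on $z_1,z_2$ only through kernels $p_\tau$, so a shift of size at most $\tau$ changes it by $\ls\tau^{1/2}\bar q_{\bf s}$. By (\ref{L2}), the times with $\min s_i<4\tau$ contribute $\ls\tau^{1/4}\bp_t$ to $\|N^2_t\|_2$. Thus
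\begin{equation}
\|N_t^2(\cdot+h)-N_t^2\|_2\ls|h|^{1/4}\bp_t(x,y).\label{reg}
\end{equation}

{\em Compactness.} For fixed $t$, (\ref{split}) gives $Q_t^{x,y}(|\om(s)-\om(s')|^4)\ls\rho_{|s-s'|}^4$. Kolmogorov's criterion controls the oscillations down to time scale $\ep^2$. On the lattice, a piece of length $\ep^2$ has bounded weight, because $\|V\|_\infty\le B\ep^{-9/8}$, $a_1\ls\ep^{-1}$ and $b\ge m$. The free walk moves a fixed distance in that time with probability $o(\ep^2)$. So the measures are tight and their limits are carried by continuous paths. By equicontinuity for a countable determining family of functions $F$, there is a subsequence along which $Q_t^{x,y}$ converges for every $t$ and every convergent choice of endpoints.

The limit family inherits the bound $q_{\bf s}\ls\bar q_{\bf s}$ on its finite dimensional densities, and also (\ref{reg}). Under a product of two limit measures, possibly from different families, we have for even $n$
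\[
\int(J^\delta-J^{\delta'})^n=\big\<N^n,(\chi_\delta-\chi_{\delta'})^{\otimes n}*N'^n\big\>.
\]
This tends to $0$ as $\delta,\delta'\to0$, and for $n=2$ it is $\ls(\delta\vee\delta')^{1/4}$. So (\ref{J}) converges almost everywhere and in all $L^p$. In the models the same formula gives $\int(J_{ij}-J^\delta(\om_i,\om_j))^2\ls\delta^{1/4}+o(1)$. Since $J^\delta$ is continuous, the measures $e^{-g\JJ}\bigotimes Q$ converge along the subsequence. In particular the limit family satisfies (\ref{split}). Letting $\delta\to0$ in the moments of the $J^\delta$, it also satisfies (\ref{multi})--(\ref{taylor}).

{\em Uniqueness.} Let $Q,Q'$ be two limit families for the same $(V,c)$. Put
\[
d_k(t)=\sup_{s\le t,\,x,\,y}\frac{\|N_s^k-N'^k_s\|_2}{s^{k/4}\bp_s(x,y)}<\infty.
\]
By Lemmas \ref{lem-pert} and \ref{lem-apriori}, $d_0(t)\ls t^{9/8}$ for small $t$. Subtracting the two expansions (\ref{taylor}) with $n=3$, and using (\ref{L2}) and (\ref{multi}), we get
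\[
d_k(t)\ls t^{9/8}+t^{1/2}\max_{j\le2}d_j(t).
\]
Hence $d_k(t)\ls t^{9/8}$ for small $t$, first for $k\le2$ and then for each $k$.

Fix $t,x,y$, put $\tau=t/n$, and let $|F|\le1$ depend on the positions at the multiples of $\tau$. Define
\[
H_i=\int\big(Q'^{\,x,z}_{i\tau}\otimes Q_{t-i\tau}^{z,y}\big)(Fe^{-gJ})\,dz,\qquad H_0=Q_t^{x,y}(F),\quad H_n=Q'^{\,x,y}_t(F).
\]
Split both $H_i$ and $H_{i+1}$ at the times $i\tau$ and $(i+1)\tau$. They differ only in the measure of the middle piece, and $F$ depends on that piece only through its endpoints. Expand $e^{-g(J_{12}+J_{23})}$ to order four. The remainder is $\ls\tau^{5/4}$ by (\ref{Jmom}). In the term of order $k\le4$, integration over the middle piece gives a constant times $\<N'^k_\tau-N_\tau^k,(L_{\om_1}+L_{\om_3})^{\otimes k}\>$. To be precise, we do this with $J^\delta$ in place of $J_{12}$ and $J_{23}$, and let $\delta\to0$ at the end. Replace $N'^k_\tau-N_\tau^k$ by its absolute value and $Fe^{-gJ_{13}}$ by $1$. By (\ref{multi}) the term is $\ls d_k(\tau)$. Thus $|H_{i+1}-H_i|\ls\tau^{9/8}$ and $|H_n-H_0|\ls\tau^{1/8}$. Refining the grid with $F$ fixed shows that $Q=Q'$.\qed

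\section{Proof of the Isomorphism Theorem}\label{sec-iso}

We return to the random lattice model of Section \ref{sec-lat}. Let $B_*\ge B$ be defined as in (\ref{B}), with $\log(e/r)\,dr$ in place of $dr$. The following lemma is proved in Section \ref{sec-lem}.

\begin{lemma}\label{lem-field}
For all $q\ge1$ and $\ell\ge0$, $\<B_*^q\>_\ell\ls(1+\|\ell\|_{-9/8})^{2q}$.
\end{lemma}

Condition on the paths, and use (\ref{Lmom}) and $\sum\zeta(\om_i)\le\|L\|_{-9/8}$. This gives
\begin{equation}
M^\ep_{\bf x,y}\Big(\big(B_*+\textstyle\sum_i\zeta(\om_i)\big)^q\Big)\ls\prod_i\bu(x_i,y_i).\label{ann}
\end{equation}
If a factor $\zeta(\om_i)$ is inserted on the left, then $\bu(x_i,y_i)$ may be omitted on the right. This follows by cutting, since $\bu*\bu\ls1$.

By (\ref{u4}) and (\ref{S}), the Fourier coefficients of $\phi$ and $\xi$ have uniformly bounded second moments. So $(\phi,\xi,B_*)$ is tight. Fix a subsequence along which it converges in law, and realize the convergence almost surely. The bound on $B_*$ implies (\ref{ui}). Thus, almost surely, the lattice models converge to $(g\xi,c)$, and this pair is admissible. For the moment define $M_{\bf x,y}$ using the joint law of the limit $(\phi,\xi)$.

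\begin{lemma}\label{lem-M}
Let $F(\phi,\xi,\om_1,\dots,\om_n)$ be a bounded continuous function, possibly multiplied by some of the indicators $1_{\{\zeta(\om_i)>\tau\}}$, $\tau>0$. Suppose that the endpoints converge to ${\bf x,y}$, and that $x_i\ne y_i$ whenever the $i$-th indicator is absent. Then $M^\ep_{\bf x,y}(F)\to M_{\bf x,y}(F)$.
\end{lemma}

{\bf Proof: } Multiply $F$ by a continuous cutoff of $B_*+\sum\zeta(\om_i)$. For fixed lifetimes the integral over the paths converges almost surely, by Theorem \ref{th-conv}. It is bounded by a constant times $\prod\bp_{t_i}(x_i,y_i)$, which is bounded under our hypothesis. So the lemma holds with the cutoff. Remove the cutoff using (\ref{ann}) and the remark following it on the lattice, and monotone convergence in the limit.\qed

The bound (\ref{gauss}) gives uniform integrability in the endpoints, so we may also integrate over any of them. It remains to identify $\xi$. For this we need to control short paths.

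\begin{lemma}\label{lem-short}
Uniformly in $x,y$ and $\tau\le1$,
\[
\int_0^\tau\big\<|K_t-p_t+A_t+g\Gamma_t|(x,y)\big\>\,dt\ls\tau^{1/4},\qquad\int_0^\tau t\,\<K_t(x,y)\>\,dt\ls\tau^{1/2}.
\]
\end{lemma}

{\bf Proof: } The time $t_0$ of Lemma \ref{lem-apriori} is now random. On $\{t\le t_0\}$ the expression inside the first expectation is $\ls B^Ct^{3/4-3/2}$. On $\{t>t_0\}$ we have $p_t+|K_t^{(1)}|\ls B^2t_0^{-3/2}$. All moments of $B$ are bounded, and the remaining contribution is
\[
M^\ep_{x,y}(t_0<\zeta\le\tau)\le\tau M^\ep_{x,y}(\zeta\,t_0^{-2})\ls\tau.
\]
This proves the first bound. The second follows from it and Lemma \ref{lem-pert}.\qed

\begin{lemma}\label{lem-wick}
The limit (\ref{wick}) exists weakly in $L^2$ and equals $2\xi(f)$.
\end{lemma}

{\bf Proof: } Let $\Psi,F$ be cylinder functions, $H=\Psi(\phi)F(\xi)$, and
\[
\Theta_\ep(x,x')=\big\<(\phi_x\phi_{x'}-u(x,x'))H\big\>.
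\]
We show that $\Theta_\ep$ converges uniformly to a continuous function. Two applications of Lemma \ref{lem-bfs}, and the identity $\int e^{-t}\Gamma_t\,dt=0$, give
\begin{align*}
\Theta_\ep(x,x')={}&M^\ep_{x,x'}\big(\Psi F(\xi+L)\big)-\<H\>\int_0^\infty e^{-t}(p_t-g\Gamma_t)(x,x')\,dt\\
&+\iint M^\ep_{(x,x'),(y,y')}\big(\partial_y\partial_{y'}\Psi\,F(\xi+L)\big)\,dy\,dy'.
\end{align*}
Let $\Theta^\tau_\ep$ be this expression with the first two terms restricted to $\zeta>\tau$ and $t>\tau$. By Lemmas \ref{lem-M} and \ref{lem-pert}, $\Theta_\ep^\tau$ converges along every convergent sequence of arguments, including those tending to the diagonal. So it converges uniformly to a continuous function. Since $|F(\xi+L)-F(\xi)|\ls\zeta$, Lemma \ref{lem-short} gives
\[
\Theta_\ep-\Theta_\ep^\tau=-\int_0^\tau\<A_tH\>\,dt+O(\tau^{1/4}).
\]
Now $\<V(z)H\>=\la\Theta_\ep(z,z)$, so $|\<A_tH\>|\le\la\|\Theta_\ep\|_\infty\,tp_t$. Hence
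\[
\|\Theta_\ep-\Theta_\ep^\tau\|_\infty\ls\tau^{1/4}+\tau^{1/2}\|\Theta_\ep\|_\infty.
\]
For one small $\tau$ this bounds $\|\Theta_\ep\|_\infty$. Letting $\tau\to0$ then shows that $\Theta_\ep$ has a continuous uniform limit $\Theta$.

Let $W_r$ be the integral in (\ref{wick}). Passing to the limit in $\ep$, and then letting $r\to0$,
\[
E(W_rH)=\int f(z)\,(p_r\otimes p_r)\Theta(z,z)\,dz\ \longrightarrow\ \int f(z)\Theta(z,z)\,dz=E(2\xi(f)H).
\]
By (\ref{u4}) and (\ref{S}), $W_r$ has bounded mean and variance. The functions $H$ span a dense subspace of $L^2$ of the law of $(\phi,\xi)$, and the lemma follows.\qed

{\bf Proof of Theorem \ref{th-iso}: } By Lemma \ref{lem-wick}, $\xi$ is an even measurable function of $\phi$, determined by $\mu$. By (F1) the law of $(\phi,\xi)$ does not depend on the subsequence, so Lemma \ref{lem-M} holds along the whole sequence.

By the lattice form of (\ref{dynkin}) and (\ref{gauss}), all moments of $\phi(f)$ are bounded uniformly in $\ep$. We may therefore pass to the limit in that identity and in Lemma \ref{lem-bfs}. This gives (i) and (iii) for continuous $F$, and hence for bounded measurable $F$.

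For (ii), take $F\ge0$. By symmetry $e^{\sqrt2\alpha\phi(1)}$ may be replaced by $\cosh(\sqrt2\alpha\phi(1))$. Expand this and apply (i). There are $(2n)!/(2^nn!)$ pairings, so
\[
E\big(e^{\sqrt2\alpha\phi(1)}F(\xi)\big)=\sum_n\frac{\alpha^{2n}}{n!}\int M_{\bf x,y}\big(F(\xi+L)\big)\,d{\bf x}\,d{\bf y}.
\]
The series converges by (\ref{gauss}), and $F=1$ gives the normalization.\qed

\section{Proofs of Lemmas \ref{lem-pert} and \ref{lem-field}}\label{sec-lem}

All the subtractions in $K^{(2)}$ are handled by one estimate. For signed measures $\Sigma_r(dz)$, $r>0$, and kernels $F_t$, set
\[
(\widehat\Sigma F)_t(x,y)=\int_0^t dr\int\Sigma_r(dz)F_{t-r}(x+z,y)-F_t(x,y)\int_0^\infty e^{-r}\Sigma_r(1)\,dr.
\]
Say that $F$ has {\em order $\beta$} if $t^{-1}|F_t|+|\partial_tF_t|+|\nabla_x^2F_t|\ls t^{\beta-1}\bp_t$ for $t\le1$.

\begin{lemma}\label{lem-sub}
Let $1<a\le3/2$. Suppose that $\Sigma_r$ is even, that $\int w_r\,d|\Sigma_r|\ls\rho_r^{-2a}$ for $r\le1$, and that $|\Sigma_r|(1)\ls r^2$ for $r\ge1$. If $F$ has order $\beta\ge1$, then $|(\widehat\Sigma F)_t|\ls t^{\beta+1-a}\bp_t$ for $t\le1$. If these bounds are uniform along a sequence in which each $\Sigma_r$ converges weakly and each $F_t$ converges uniformly, then each $(\widehat\Sigma F)_t$ converges uniformly.
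\end{lemma}

{\bf Proof: } For $r\le t/2$, Taylor's formula and (\ref{shift}) give
\begin{align*}
&\big|\tfrac12F_{t-r}(x+z,y)+\tfrac12F_{t-r}(x-z,y)-e^{-r}F_t(x,y)\big|\\
&\qquad\ls t^\beta\bp_t(x,y)\,w_t(z)\Big(\frac rt+1\wedge\frac{|z|^2}t\Big)\ls t^\beta\bp_t(x,y)\,\frac{\rho_r^2}t\,w_r(z).
\end{align*}
For the last step consider $|z|\le\rho_t$ and $|z|>\rho_t$ separately. Since $\rho_r^{2-2a}\le r^{1-a}$, this range contributes $\ls t^{\beta+1-a}\bp_t$. So does the subtracted integral over $r>t/2$. By (\ref{shift}), what remains is $\ls t^{-a}\int_0^{t/2}s^\beta(t/s)^{3/2}ds\;\bp_t$, which has the same size. These bounds also justify dominated convergence.\qed

{\bf Proof of Lemma \ref{lem-pert}: } Let $\sigma_r=vp_r$. It satisfies the hypotheses of Lemma \ref{lem-sub} with $a=3/2$, and $tp_t$ has order one. Since convolutions commute, $\Gamma=\widehat\sigma(tp_t)$, so $|\Gamma_t|\ls t^{1/2}\bp_t$. For $t\ge1$ the same proof, with the integral split at $r=1/2$, gives $|\Gamma_t|\ls t^2$ and convergence. Also
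\begin{equation}
\int_0^\infty e^{-t}\Gamma_t\,dt=u*u*(vu)-a_1\,u*u,\label{lap}
\end{equation}
which vanishes on the lattice. By (\ref{pVp}), $|A_t|\ls Bt^{7/16}\bp_t$. This deals with $K^{(1)}$. Next,
\[
K_t^{(2)}=P_t^{x,y}\Big(\tfrac12\<V,L\>^2+g\<V,L\>\gamma+\tfrac12g^2\gamma^2-bt\Big).
\]
The term $mtp_t$ is harmless. We take the others in turn.

{\em Two intersections.} In $\frac12\gamma^2$ the two time intervals are disjoint, nested or crossing. Let $\sigma^\times_r$ be the image under $z=z_1+z_2+z_3$ of the measure
\[
\int_{r_1+r_2+r_3=r}v(z_1+z_2)v(z_2+z_3)\prod_{i=1}^3p_{r_i}(z_i)\,dz_i.
\]
By (\ref{lap}), $a_2=\int e^{-r}(\sigma_r^\times(1)+\int v\Gamma_r)\,dr$. The three cases therefore give
\begin{equation}
P_t^{x,y}(\tfrac12\gamma^2-a_2t)=\widehat\sigma\,\widehat\sigma(t^2p_t/2)+\widehat{v\Gamma}(tp_t)+\widehat{\sigma^\times}(tp_t).\label{gg}
\end{equation}
Applying Lemma \ref{lem-sub} to $t^2p_t$, $\partial_t(t^2p_t)$ and $t^2\nabla^2p_t$ shows that $\widehat\sigma(t^2p_t)$ has order $3/2$. So the first term is $\ls t\bp_t$. We have $\int w_rv|\Gamma_r|\ls\rho_r^{-2}$. By (\ref{heat}),
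\[
\int w_r\,d\sigma_r^\times\ls\int_{r_1+r_2+r_3=r}\int(v*\bp_{r_1})\,\bp_{r_2}\,(v*\bp_{r_3})\,dz\ls\rho_r^{-2}.
\]
Here we used the $L^1$ norm for the factor with the smallest time and supremum norms for the others, which gives $\rho_r^{-3}(r_ir_j)^{-3/4}$, with $r_i,r_j$ the two smaller times. The same argument gives $\sigma_r^\times(1)\ls r^2$ for $r\ge1$. Lemma \ref{lem-sub} with $a=5/4$ now bounds the last two terms of (\ref{gg}) by $t^{3/4}\bp_t$.

{\em One intersection and one $V$.} If $V$ is met after the interval of the intersection, we obtain $\widehat\sigma F$ with $F_t=\int_0^tsp_sVp_{t-s}\,ds$. Since $\partial_tF_t=\int_0^t(p_s+s\Delta p_s)Vp_{t-s}\,ds$, (\ref{pVp}) shows that $F/B$ has order $23/16$. This term is $\ls Bt^{15/16}\bp_t$. If $V$ is met before the interval we obtain the transposed kernel. These two terms account for the whole subtraction $a_1tA_t$. If $V$ is met inside the interval we obtain
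\begin{equation}
\int_0^tdr\int dh\,v(h)\int_0^{t-r}ds\int p_s(x,z)A_r(z,z+h)p_{t-r-s}(z,y-h)\,dz.\label{inside}
\end{equation}
The function $z\mapsto A_r(z,z+h)$ is the convolution of $V$ with a positive measure of mass $rp_r(h)$. Hence
\begin{equation}
\|A_r(\cdot,\cdot+h)\|_{-9/8}\le Brp_r(h).\label{Adiag}
\end{equation}
For $r\le t/2$, (\ref{Adiag}) and (\ref{pVp}) bound the $dr$ integrand in (\ref{inside}) by a constant times $Br^{-1/2}t^{7/16}\bp_t$. For $r>t/2$, the pointwise bound on $A_r$ and (\ref{shift}) give $B(t-r)^{-1/2}t^{7/16}\bp_t$. So (\ref{inside}) is $\ls Bt^{15/16}\bp_t$.

{\em Two $V$'s.} With $I=p_sVp_rVp_{s'}$, this term and its subtraction equal
\begin{equation}
\int_{s+r+s'=t}\big(I-c(r)p_{s+s'}\big)+\widehat{c\,\delta_0}(tp_t).\label{VV}
\end{equation}
The last term is $\ls t^{3/4}\bp_t$ by Lemma \ref{lem-sub}. Lemma \ref{lem-norm}(i), applied to each $V$, gives
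\[
|I|\ls B^2(s\wedge r)^{-9/16}(s'\wedge r)^{-9/16}\bp_t.
\]
The integral of this over $\{r>s\wedge s'\}$ is $\ls B^2t^{7/8}\bp_t$. The integral of $c(r)p_{s+s'}$ over that set is $\ls\int_0^tr^{-1}(r\wedge(t-r))(t/(t-r))^{3/2}dr\,\bp_t\ls t\bp_t$.

Now let $r\le s\wedge s'$. Lemma \ref{lem-norm}(i), at scale $r$ and with the test function $(p_s(x,\cdot)-p_s(x,z))p_{r/2}(\cdot,z)$, gives
\[
\big|p_sVp_{r/2}(x,z)-p_s(x,z)\,(p_{r/2}V)(z)\big|\ls B\rho_r^{-9/8}(\rho_r/\rho_s)\,\bp_s(x,z).
\]
Write $I=(p_sVp_{r/2})(p_{r/2}Vp_{s'})$ and use this in both factors. We obtain
\[
I-c(r)p_{s+s'}=p_sZ_rp_{s'}+O\big(B^2r^{-5/8}(s\wedge s')^{-1/2}\bp_t\big).
\]
By (\ref{pVp}), $|p_sZ_rp_{s'}|\ls\|Z_r\|_{-1/2}(s\wedge s')^{-1/4}\bp_t$. The integral over this region is therefore $\ls B^2t^{3/4}\bp_t$. This proves the bound on $K^{(2)}$.

{\em Convergence.} At fixed positive times, every kernel or measure in the integrands above converges, to a limit depending only on $(V,c)$. This follows from the convergence of $V_n$, $c_n$, $v$ and the heat kernels, together with Lemma \ref{lem-norm}(i). Our bounds give dominated convergence, except for the term containing $Z_r$. For that term the range $r<\tau$ is controlled by (\ref{ui}), while $Z_r$ is uniformly bounded for $r\ge\tau$.\qed

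{\bf Proof of Lemma \ref{lem-field}: } Put $\Lambda=1+\|\ell\|_{-9/8}$. Moments and covariances refer to $\<\cdot\>_\ell$, and we may assume that $q>24$.

{\em Means.} Let $k=\bu^2*\ell$. By (\ref{heat}), $\bu^2\ls\int_0^1\rho_s^{-1}p_s\,ds$, so that $p_rk\ls\Lambda\rho_r^{-1/8}$. Differentiating $S_{s\ell}$ in $s$ and using (F3), $0\le S-S_\ell\le2\la S\ell S$. With (\ref{S}) this gives
\[
|S_\ell(x,y)-u(x,y)|\ls1+k(x)+k(y).
\]
In particular $|\<p_rV(x)\>_\ell|\ls\Lambda\rho_r^{-1/8}$. Next, ${\rm Cov}(\phi_x^2,\phi_y^2)=2S_\ell(x,y)^2+u_4(x,x,y,y)$, and by (\ref{u4}) the last term is $O(\bu^2*\bu^2)=O(\bu)$. Hence
\[
|{\rm Cov}(\phi_x^2,\phi_y^2)-2u(x,y)^2|\ls\bu(x,y)(1+k(x)+k(y)).
\]
Integrating against two heat kernels and recalling (\ref{Vc}),
\begin{equation}
|\<Z_r(x)\>_\ell|\ls\Lambda^2\rho_r^{-9/8}.\label{Zmean}
\end{equation}

{\em Moments of $V$.} Let $f=p_r(x,\cdot)$ and let $h(s)$ be the Hilbert--Schmidt norm of $f^{1/2}S_{\ell-sf}f^{1/2}$. By (F3), $0\le h'\le2\la h^2$, and $h(0)\ls\rho_r^{-1}$ by (\ref{S}). So $h(s)\ls\rho_r^{-1}$ when $|s|$ is at most a small constant times $\rho_r$. By (\ref{u4}), the second derivative of $\log\<e^{s\<V,f\>}\>_\ell$ is at most $2\la^2h(s)^2$. Thus the centered variable $\rho_r(p_rV(x)-\<p_rV(x)\>_\ell)$ has a uniformly bounded exponential moment, and
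\begin{equation}
\|p_rV(x)\|_{L^q}\ls\Lambda\rho_r^{-1}.\label{Vmom}
\end{equation}
By Lemma \ref{lem-norm}(ii), the $L^q$ norm of $\|V\|_{-9/8}$ is $\ls\Lambda$.

{\em Fluctuations of $Z_r$.} Let $X_x=\rho_r\,p_{r/2}V(x)$ and $\vartheta=(1+|x-y|/\rho_r)^{-1}$. By (\ref{u4}), ${\rm Cov}(X_x,X_y)\ls\vartheta^2$. The $X_x$ are increasing functions of $\phi^2$. If $\psi$ has Lipschitz constant $R'$, then $R'X_x\pm\psi(X_x)$ are also increasing, and (F3) gives Newman's inequality \cite{N},
\[
|{\rm Cov}(\psi(X_x),\psi(X_y))|\le R'^2\,{\rm Cov}(X_x,X_y).
\]
Take $\psi(X)=X^2\wedge R^2$ with $R=\Lambda\vartheta^{-1/2}$, so that $R'=2R$. By (\ref{Vmom}), $\|X^2-\psi(X)\|_{L^2}\le\|X\|_{L^8}^4/R^2\ls\Lambda^2\vartheta$. Therefore
\[
|{\rm Cov}(X_x^2,X_y^2)|\ls\Lambda^4\vartheta\le\Lambda^4\rho_r\,\bu(x,y).
\]
Let $\tilde Z_r=Z_r-\<Z_r\>_\ell$. The variable $\rho_r^2\,p_s\tilde Z_r(x)$ thus has $L^2$ norm $\ls\Lambda^2(\rho_r/\rho_s)^{1/2}$. Its $L^{2q}$ norm is $\ls\Lambda^2$ by (\ref{Vmom}). By interpolation its $L^q$ norm is $\ls\Lambda^2(\rho_r/\rho_s)^{\delta}$, with $\delta=1/(2q-2)$. Since $\delta+3/q<1/2$, Lemma \ref{lem-norm}(ii) shows that $\|\tilde Z_r\|_{-1/2}$ has $L^q$ norm $\ls\Lambda^2\rho_r^{-2+\delta}$. This bound and (\ref{Zmean}) are integrable against $\log(e/r)\,dr$, uniformly in $\ep$. Minkowski's inequality completes the proof.\qed

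\section{Decomposition of the Wick square into loops}\label{sec-loop}

Consider the Poisson process of loops in $\T_\ep$ with intensity $\frac12\int dx\int t^{-1}e^{-t}P_t^{x,x}\,dt$. By Le Jan's theorem \cite{LJ}, its total occupation density $\ell$ is distributed as half the square of the Gaussian field with covariance $u$. Symanzik's loop gas $\LL$ is obtained by weighting this process by $e^{-U(\ell)}$ and normalizing. Thus $\xi=\ell-\frac12u(0)$ has the same law as in Section \ref{sec-lat}. By (\ref{QU}), Mecke's formula for Poisson processes gives the lattice form of (\ref{gibbs}) and, on iteration,
\begin{equation}
E\sum_{\om_1,\dots,\om_n\in\LL\ {\rm distinct}}F(\xi,\om_1,\dots,\om_n)=\frac1{2^n}\int M^\ep_{\bf x,x}\Big(\frac{F(\xi+L,\om_1,\dots,\om_n)}{\prod_i\zeta(\om_i)}\Big)d{\bf x}.\label{corr}
\end{equation}
Collections of loops are said to converge if the sums over them of bounded continuous functions vanishing for small lifetimes converge.

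\medskip
{\bf Proof of Theorem \ref{th-loop}: } Suppose that $|F|\le1$ and that $F$ vanishes unless all lifetimes exceed $\tau$. Using $1/\zeta\le\zeta/\tau^2$, cutting each loop and applying (\ref{gauss}), we see that (\ref{corr}) is at most $(\|S\|_2^2/(2\tau^2))^n$. For continuous $F$ it converges as $\ep\to0$, by Lemma \ref{lem-M}. The case $n=1$ gives tightness of $\LL$. Let $0\le k\le1$ be continuous and vanish for small lifetimes, and let $F_0$ be bounded and continuous. Expanding the product and using our bound shows that $E(F_0(\xi)\prod_{\om\in\LL}(1-k(\om)))$ converges. Hence $(\LL,\xi)$ converges in law.

To prove (\ref{gibbs}) it suffices to consider bounded continuous $F$ vanishing when $\zeta(\om)$ is small. The left side converges because the number of long loops has bounded second moment. The right side converges by the proof of Lemma \ref{lem-M}, with $\LL$ in place of $\phi$.

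It remains to prove (\ref{occ}). On the lattice let $X=\sum_{\zeta(\om)\le\tau}L_\om(f)$, and put
\[
\bar X=\frac12\int_0^\tau\!\!\int f(z)K_t(z,z)\,dz\,dt,\qquad x_0=\frac12\int_0^\tau\!\!\int f(z)(p_t-g\Gamma_t)(z,z)\,dz\,dt.
\]
The number $x_0$ is not random. By (\ref{Adiag}) and Lemma \ref{lem-norm}(i), $|\int f(z)A_t(z,z)\,dz|\ls Bt^{-1/2}$. So Lemma \ref{lem-short} gives $E|\bar X-x_0|\ls\tau^{1/4}$.

Let $\psi(x)=(-1)\vee(x\wedge1)$. The lattice form of (\ref{gibbs}) gives
\[
E\big(X\psi(X-x_0)\big)=\frac12E\int dx\int_0^\tau\frac{dt}t\,Q_t^{x,x}\big(L_\om(f)\,\psi(X+L_\om(f)-x_0)\big).
\]
Removing $L_\om(f)$ from the argument of $\psi$ costs $\ls\tau^{1/2}$, by the second bound of Lemma \ref{lem-short}. The measure $\int Q_t^{x,x}dx$ is invariant under cyclic time shifts, so what remains is $E(\bar X\psi(X-x_0))$. Hence
\[
E\big(|X-x_0|\wedge|X-x_0|^2\big)=E\big((X-x_0)\psi(X-x_0)\big)\ls\tau^{1/4},
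\]
and $E|X-EX|\ls\tau^{1/8}$. Since $\xi(f)-Y_\tau-X$ is constant,
\[
E\big|\xi(f)-E\xi(f)-(Y_\tau-EY_\tau)\big|\ls\tau^{1/8}.
\]
For fixed $\tau$, the variables $\xi(f)$ and $Y_\tau$ have second moments bounded in $\ep$, the latter by (\ref{corr}) and cutting. Almost surely no limiting loop has lifetime exactly $\tau$. So the inequality passes to the limit $\ep\to0$, which proves (\ref{occ}).\qed

\begin{thebibliography}{99}

\bibitem{AKLN} S. Albeverio, S. Kusuoka, S. Liang and M. Nakashima, Stochastic quantization of the three-dimensional polymer measure via the Dirichlet form method, arXiv:2311.05797.

\bibitem{BG} N. Barashkov and M. Gubinelli, The $\Phi^4_3$ measure via Girsanov's theorem, {\it Electron. J. Probab.} {\bf 26} (2021).

\bibitem{BD} R. Bauerschmidt and B. Dagallier, Log-Sobolev inequality for the $\varphi^4_2$ and $\varphi^4_3$ measures, {\it Comm. Pure Appl. Math.} {\bf 77} (2024); arXiv:2202.02295.

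\bibitem{Bo} E. Bolthausen, On the construction of the three dimensional polymer measure, {\it Probab. Theory Related Fields} {\bf 97} (1993), 81--101.

\bibitem{BFF} A. Bovier, G. Felder and J. Fr\"ohlich, On the critical properties of the Edwards and the self-avoiding walk model of polymer chains, {\it Nuclear Phys. B} {\bf 230} (1984), 119--147.

\bibitem{BFS1} D. Brydges, J. Fr\"ohlich and A. Sokal, The random-walk representation of classical spin systems and correlation inequalities. II. The skeleton inequalities, {\it Comm. Math. Phys.} {\bf 91} (1983), 117--139.

\bibitem{BFS2} D. Brydges, J. Fr\"ohlich and A. Sokal, A new proof of the existence and nontriviality of the continuum $\varphi^4_2$ and $\varphi^4_3$ quantum field theories, {\it Comm. Math. Phys.} {\bf 91} (1983), 141--186.

\bibitem{BFSp} D. Brydges, J. Fr\"ohlich and T. Spencer, The random walk representation of classical spin systems and correlation inequalities, {\it Comm. Math. Phys.} {\bf 83} (1982), 123--150.

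\bibitem{CC} G. Cannizzaro and K. Chouk, Multidimensional SDEs with singular drift and universal construction of the polymer measure with white noise potential, {\it Ann. Probab.} {\bf 46} (2018), 1710--1763.

\bibitem{D} E. B. Dynkin, Gaussian and non-Gaussian random fields associated with Markov processes, {\it J. Funct. Anal.} {\bf 55} (1984), 344--376; Polynomials of the occupation field and related random fields, {\it ibid.} {\bf 58} (1984), 20--52.

\bibitem{FKSS} J. Fr\"ohlich, A. Knowles, B. Schlein and V. Sohinger, Interacting loop ensembles and Bose gases, arXiv:2012.05110.

\bibitem{G} M. Gubinelli, Controlling rough paths, {\it J. Funct. Anal.} {\bf 216} (2004), 86--140.

\bibitem{GH} M. Gubinelli and M. Hofmanov\'a, A PDE construction of the Euclidean $\Phi^4_3$ quantum field theory, {\it Comm. Math. Phys.} {\bf 384} (2021), 1--75.

\bibitem{H} M. Hairer, A theory of regularity structures, {\it Invent. Math.} {\bf 198} (2014), 269--504.

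\bibitem{HS} M. Hairer and R. Steele, The $\Phi^4_3$ measure has sub-Gaussian tails, {\it J. Stat. Phys.} {\bf 186} (2022); arXiv:2102.11685.

\bibitem{LJ} Y. Le Jan, {\it Markov Paths, Loops and Fields}, Lecture Notes in Math. 2026, Springer, 2011.

\bibitem{LMR} Y. Le Jan, M. B. Marcus and J. Rosen, Intersection local times, loop soups and permanental Wick powers, {\it Mem. Amer. Math. Soc.} {\bf 247} (2017).

\bibitem{N} C. M. Newman, Normal fluctuations and the FKG inequalities, {\it Comm. Math. Phys.} {\bf 74} (1980), 119--128.

\bibitem{P} Y. M. Park, Convergence of lattice approximations and infinite volume limit in the $(\lambda\phi^4-\sigma\phi^2-\mu\phi)_3$ field theory, {\it J. Math. Phys.} {\bf 18} (1977), 354--366.

\bibitem{R} J. Rosen, Intersection local times for interlacements, {\it Stochastic Process. Appl.} {\bf 124} (2014), 1849--1880.

\bibitem{Sym} K. Symanzik, Euclidean quantum field theory, with an appendix by S. R. S. Varadhan, in {\it Local Quantum Theory} (R. Jost, ed.), Academic Press, 1969.

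\bibitem{Sz} A.-S. Sznitman, An isomorphism theorem for random interlacements, {\it Electron. Commun. Probab.} {\bf 17} (2012), no. 9; On scaling limits and Brownian interlacements, {\it Bull. Braz. Math. Soc.} {\bf 44} (2013), 555--592.

\bibitem{W} J. Westwater, On Edwards' model for long polymer chains, {\it Comm. Math. Phys.} {\bf 72} (1980), 131--174; On Edwards' model for polymer chains. III, {\it ibid.} {\bf 84} (1982), 459--470.

\end{thebibliography}
\end{document}
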